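\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Rmk}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\q}{\mathbb Q}\newcommand{\z}{\mathbb Z}\newcommand{\br}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\e}{\epsilon}\newcommand{\op}{\operatorname}
\newcommand{\bG}{\mathbf G}\newcommand{\bL}{\mathbf L}\newcommand{\bT}{\mathbf T}
\newcommand{\bH}{\mathbf H}\newcommand{\bI}{\mathbf I}\newcommand{\bJ}{\mathbf J}
\newcommand{\bN}{\mathbf N}\newcommand{\bM}{\mathbf M}\newcommand{\bB}{\mathbf B}
\newcommand{\bZ}{\mathbf Z}\newcommand{\cT}{\mathcal T}\newcommand{\cU}{\mathcal U}
\newcommand{\Pic}{\op{Pic}}\newcommand{\Br}{\op{Br}}\newcommand{\Nm}{\op{Nm}}
\newcommand{\SL}{\op{SL}}\newcommand{\PGL}{\op{PGL}}\newcommand{\He}{\op{H}}
\newcommand{\Av}{\op{Av}}\newcommand{\supp}{\op{supp}}\newcommand{\ad}{\mathrm{ad}}

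\begin{document}

\title[Spherical varieties and adelic periods]{Manin's and Peyre's conjectures for spherical varieties and adelic periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth projective spherical variety with a rational point over a number field $K$. We prove Manin's conjecture, with Peyre's constant, for every anticanonical height on $X$, outside an explicit thin set. We also show that the points counted are equidistributed for Peyre's measure. No hypothesis is made on the $K$-form of the group or on the generic stabilizer. The proof combines the Siegel--Weil formula on a universal torsor with the equidistribution of adelic periods, for which we prove a nondivergence theorem for adelic tori.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a number field and $X$ a smooth projective $K$-variety of Fano type. Manin's conjecture (\cite{FMT}, \cite{BM}), as refined in \cite{Pe1}, \cite{BT} and \cite{Pe2}, predicts an asymptotic formula for the number of rational points of bounded anticanonical height outside a thin set. Many of the known cases have a common feature: a connected reductive group acts on $X$, and over $\bar K$ a Borel subgroup has a dense orbit. Such varieties are called \emph{spherical}.

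Among spherical varieties, the conjecture is known for flag varieties (\cite{FMT}, \cite{Pe1}), toric varieties \cite{BT}, toric bundles over flag varieties \cite{ST}, and wonderful compactifications of adjoint groups. The last case is due to Shalika, Takloo-Bighash and Tschinkel \cite{STT} and, by adelic mixing, to Gorodnik, Maucourant and Oh \cite{GMO}. Gorodnik and Oh \cite{GO} treated certain homogeneous spaces with semisimple stabilizer, and Blomer, Br\"udern, Derenthal and Gagliardi \cite{BBDG} treated families of semisimple rank one. Recently Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT} settled the compactifications of $\bG/\bH$ with $\bG$ simply connected semisimple, $\bH$ connected reductive and $[\bH,\bH]$ spherical.

Here we prove the conjecture for all smooth projective spherical varieties. The group need not be quasi-split, and the generic stabilizer may be non-reductive and disconnected.

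\subsection{Heights and Peyre's constant}
Throughout, $X$ is a smooth projective variety of positive dimension over $K$ with $X(K)\ne\emptyset$, spherical under a connected reductive $K$-group $\bG_0$. Its open orbit is $U$, and $\bL$ is the simply connected cover of $[\bG_0,\bG_0]$.

Fix an adelic metric on $-K_X$. It defines a height $\He$ on $X(K)$ and Peyre's Tamagawa measure $\tau_{\He}$ on $X(\A)$. Let $b$ be the rank of $\Pic X$. Put $\mathfrak a=\op{Hom}(\Pic X,\br)$, with the measure for which $\op{Hom}(\Pic X,\z)$ has covolume one. Let $\Lambda\subset\mathfrak a$ be the dual of the effective cone, and set
$$\kappa(y)=\langle -K_X,y\rangle,\qquad \alpha(X)=\frac1{(b-1)!}\int_\Lambda e^{-\kappa(y)}dy,\qquad \beta(X)=\#H^1(K,\Pic X_{\bar K}).$$
We write $X(\A)^{\Br}$ for the Brauer--Manin set.

\subsection{The number of rational points}
The group $\bL$ acts in a unique way on every line bundle over $X_{\bar K}$. For $x\in U(K)$, let $\bI_x$ be the $K$-subgroup of $\bL$ which fixes $x$ and acts trivially on the fibre at $x$ of each of these bundles. Put
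$$X(K)^\flat=\{x\in U(K):\ \bI_x\text{ has no nontrivial $K$-character}\}.$$

\begin{Thm}\label{mt}
The set $X(K)-X(K)^\flat$ is thin, and as $T\to\infty$,
$$\#\{x\in X(K)^\flat:\He(x)\le T\}\sim\alpha(X)\beta(X)\,\tau_{\He}(X(\A)^{\Br})\cdot T(\log T)^{b-1}.$$
\end{Thm}

\begin{Rmk}\rm
(1) It is not always enough to remove a closed subset. The Hilbert scheme of two points of $\mathbb P^2$ is spherical, and its set $X(K)^\flat$ consists of the pairs of conjugate quadratic points. The pairs of rational points contribute to the leading term and must be removed \cite{LR}.

(2) We treat only anticanonical heights and obtain no error term. For wonderful compactifications of adjoint groups, \cite{STT} and \cite{GMO} give more in both respects.
\end{Rmk}

\subsection{Equidistribution of rational points}
The asymptotic formula is the case $\psi=1$ of the following.

\begin{Thm}\label{e}
For any $\psi\in C(X(\A))$,
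$$\lim_{T\to\infty}\frac1{T(\log T)^{b-1}}\sum_{x\in X(K)^\flat,\ \He(x)\le T}\psi(x)=\alpha(X)\beta(X)\int_{X(\A)^{\Br}}\psi\,d\tau_{\He}.$$
\end{Thm}

\subsection{Counting and volume on a universal torsor}
Let $\bT$ be the torus with character group $\Pic X_{\bar K}$, and let $\pi:\cT\to X$ be a universal torsor. A gauge form $\omega$ on $\cT$ defines a Tamagawa measure $\tau$ on $\cT(\A)$, with no convergence factors. Fix a continuous homomorphism $y\mapsto a_y$ from $\mathfrak a$ to the $\q$-split component of $\bT(K\otimes\br)$ such that $|\chi(a_y)|=e^{\langle\chi,y\rangle}$ for $\chi\in\Pic X$. Then $a_y$ multiplies volumes by $e^{\kappa(y)}$. Let $\cT(K)^\flat$ be the preimage of $X(K)^\flat$ in $\cT(K)$, and set
$$N_y(f)=e^{-\kappa(y)}\sum_{x\in\cT(K)^\flat}f(a_y^{-1}x).$$
We say that $y\to\infty$ \emph{regularly} if $|y|\to\infty$ and $y/|y|$ stays in a compact subset of the interior of $\Lambda$.

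\begin{Thm}\label{tors}
For $f\in C_c(\cT(\A))$, the function $N_y(f)$ is bounded on $\mathfrak a$, and $N_y(f)\to\tau(f)$ as $y\to\infty$ regularly.
\end{Thm}

The passage from such a statement to Theorem \ref{e} follows Salberger \cite{Sal} and Peyre. Counting with all heights prescribed was proposed in \cite{Pe3} and is also the framework of \cite{TTT}.

As in \cite{DRS}, \cite{EM}, \cite{BR} and \cite{GO}, we first average the count over $\bL(\A)/\bL(K)$. The equations of the boundary divisors map $\cT$ to an affine space. The general fibres are homogeneous under $\bL$ and have \emph{connected} stabilizers, even if $U$ does not. So the Siegel--Weil formula applies to each fibre, and we evaluate the sum over the fibres.

\subsection{Adelic periods}
To remove the average, we show that most periods of the stabilizers equidistribute. Unipotent dynamics reduces this to showing that rational vectors fixed by the unipotent elements of the stabilizer have large height. For eigenvectors of the whole connected stabilizer this follows from sphericity; an argument of this kind is used in \cite{TTT}. In general there are many other such vectors, and a torus moves them.

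The new tool is Theorem \ref{nd}. It says that along an adelic torus orbit, up to a small power, short vectors arise only from invariant subspaces. Its proof uses a function of the type introduced in \cite{EMM}. As in \cite{BL}, it plays many auxiliary primes against the product formula. Some factors of type $A_1$ are not reached by unipotent elements. For these we use Duke's theorem and the adelic mixing of \cite{GMO}.

\subsection{Organization of the paper}
Section \ref{s2} contains the geometry of the torsor. Section \ref{s3} collects the results on adelic periods, and Section \ref{s4} computes the averaged count. Theorem \ref{tors} is proved in Section \ref{s5}, and Theorems \ref{mt} and \ref{e} are deduced in Section \ref{s6}.

\section{Notation and preliminaries}\label{s2}

\subsection{}
For a connected linear $K$-group $\bJ$, let $\bJ(\A)^1$ be the common kernel of the adelic norms of its $K$-characters. Put $[\bJ]=\bJ(\A)^1/\bJ(K)$, with its invariant probability measure. The common kernel $\bJ^+$ of all geometric characters is the subgroup generated by unipotent elements. We call $\bJ$ split over a field if it has a split maximal torus. For $\chi\in\Pic X_{\bar K}$, we write $\langle\chi,y\rangle$ for the value of $y$ on the Galois average of $\chi$. If $\chi$ is effective and nonzero, then $\langle\chi,y\rangle\gg|y|$ as $y\to\infty$ regularly.

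We use the following standard facts \cite{Ti}. The variety $X_{\bar K}$ is rational and has finitely many Borel orbits. Its effective cone is polyhedral and contains $-K_X$ in its interior. The identity component of the group of equivariant automorphisms of $U$ acts on $X$. For any spherical subgroup $\bH$ of a reductive group:
\begin{itemize}
\item $N(\bH)/\bH$ is diagonalizable;
\item the eigenspaces of $\bH$ in an irreducible representation are lines;
\item each simple root moves at most two colours, that is, Borel-stable prime divisors of the homogeneous space.
\end{itemize}

\subsection{}\label{group}
Replace $\bG_0$ by its image in $\op{Aut}X$, and enlarge its centre by the identity component of the group of equivariant automorphisms of $U$. This changes neither $U$ nor $X(K)^\flat$.

Over $\bar K$, a finite cover of $\bG_0$ acts on $\cT$. Hence the $\bT$-equivariant automorphisms of $\cT$ lying over $\bG_0$ form a connected reductive $K$-group $\bG_1$, a central extension of $\bG_0$ by $\bT$. Choose a central extension $\bG$ of $\bG_1$ by a quasi-trivial torus $\bZ$ such that $[\bG,\bG]=\bL$.

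The open orbit $\cU=\pi^{-1}U$ of $\bG$ is spherical. Let $\bH_u\subset\bG$ be the stabilizer of $u\in\cU$. Then $\bH_u/\bZ$ is the stabilizer of $\pi(u)$ in $\bG_0$, and it embeds in $\bG^{\ad}$. The group $\bI_u=\bH_u\cap\bL$ is the group $\bI_{\pi(u)}$ of the introduction. Let $\cT^\circ$ be the union of the orbits of codimension at most one.

\subsection{}
Let $R$ be the ring of regular functions on $\cT_{\bar K}$. It is finitely generated and factorial, its units are constant, and $\cT_{\bar K}$ is open in $\op{Spec}R$ \cite{Br}. Fix a Borel subgroup $\bB$ of $\bG_{\bar K}$, with unipotent radical $\bB^+$. Let $t_\alpha\in R$, $\alpha\in\mathcal A$, be equations of the prime divisors $D_\alpha\subset X-U$, and let $z_D\in R$ be equations of the colours $D$. Every $\bB$-eigenvector in $R$ is a monomial in these, and distinct monomials have distinct weights. So $R^{\bB^+}$ is the polynomial ring $\bar K[t_\alpha,z_D]$.

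We choose the $t_\alpha$ to be permuted by the Galois group. They define a $K$-morphism $t:\cT\to S$, where $S$ is the affine space of the \'etale algebra attached to $\mathcal A$. Put $\Nm c=\prod_\alpha c_\alpha$, and let $S^\circ$ be the torus $\Nm\ne0$. The group $\bG$ acts on $S$ through a surjection $\bG\to S^\circ$. The units on $\cU_{\bar K}$ are the monomials in the $t_\alpha$, so $\cU/\bL=S^\circ$. Thus for $c\in S^\circ$ the fibre
$$Y_c=\cU\cap t^{-1}(c)$$
is homogeneous under $\bL$.

By Rosenlicht's theorem, the open $\bB$-orbit is the product of an affine space and a torus. Its units are the monomials in $t_\alpha,z_D$, so these are coordinates on the torus. On each $Y_c$, the divisors of the $z_D$ are nonempty, reduced and without common components. Indeed this holds for general $c$, and $\bB$ is transitive on $S^\circ$.

\begin{Lem}\label{special}
\begin{enumerate}
\item Let $c\in S(\bar K)$ have exactly one zero coordinate. Then $\cT^\circ\cap t^{-1}(c)$ is nonempty and irreducible, and $t$ is smooth along it. The $z_D$ are nonzero in its function field, and a monomial in them is an $n$-th power there only if $n$ divides all exponents.
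\item The pair $(X,\sum D_\alpha)$ is log canonical.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) If $c_\alpha=0$, the dense orbit of $\{t_\alpha=0\}$ maps equivariantly onto the orbit of $c$. This gives nonemptiness and smoothness. Let $R_c=R/(t_\beta-c_\beta:\beta\in\mathcal A)$. By complete reducibility for $\bL$, we have $R_c^{\bB^+}=\bar K[z_D]$. This is a normal domain, hence so is $R_c$ \cite[Appendix D]{Ti}. Our fibre is open in $\op{Spec}R_c$, so it is irreducible. An $n$-th root of a monomial with nonnegative exponents lies in $R_c$ by normality. It is $\bB^+$-invariant, so it lies in $\bar K[z_D]$.

(2) Let $\rho:X'\to X$ be a smooth toroidal resolution, with reduced boundary $\partial'$. This boundary has normal crossings, and $-K_{X'}-\partial'$ is globally generated \cite{BB}. By the negativity lemma, the exceptional divisor $K_{X'}+\partial'-\rho^*(K_X+\sum D_\alpha)$ is effective.
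\end{proof}

Colours correspond to $\bG$-stable prime divisors in the product of $\cU$ with the variety of Borel subgroups. So the Galois group permutes them; let $K_D$ be the field of definition of $D$. The components of $\{z_D=0\}\cap Y_c$, as $c$ varies, form a $\bG$-equivariant, geometrically connected, finite \'etale cover $S_D\to S^\circ$ over $K_D$.

\begin{Lem}\label{stab}
\begin{enumerate}
\item The groups $\bI_u$ are connected.
\item Each $S_D\to S^\circ$ has degree at most $2$. In degree $2$ it is obtained by adjoining $\sqrt{d_D}$, where $d_D$ is a constant times a $K_D$-character of $S^\circ$ which is not a square.
\item For $c\in S^\circ(K)$, the group $\Pic Y_{c,\bar K}$ is free, and the Galois representation on it is rationally
$$\rho_c=\bigoplus_D\op{Ind}_{K_D}^K\chi_{d_D(c)}.$$
Here $D$ runs over the colours of degree $2$ up to conjugacy, and $\chi_d$ is the character of order at most $2$ attached to $\sqrt d$.
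\item Call $c$ \emph{admissible} if no $d_D(c)$ is a square in $K_D$. Then $\cT(K)^\flat$ is the union of the $Y_c(K)$ with $c$ admissible, and $X(K)-X(K)^\flat$ is thin.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Work over $\bar K$. The open set $\prod z_D\ne0$ of $Y_c$ is the product of an affine space and a torus with coordinates $z_D$. So $\pi_1(Y_c)$ is abelian, and every cyclic \'etale cover is given by a root of a monomial in the $z_D$. Each $z_D$ has a simple zero on $Y_c$ along which the others are units, so this cover is trivial. Hence $\bL/\bI_u^0\to Y_c$ is an isomorphism.

(2) The variety $Y_c$ is spherical under the identity component of the stabilizer of $c$ in $\bG$. The components of $\{z_D=0\}\cap Y_c$ are among its colours. They are permuted transitively by the stabilizer of $c$ in $\bB$, so they are moved by the same simple roots. Hence there are at most two. The description of the cover follows from $\Pic S^\circ_{K_D}=0$.

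(3) The Picard group is generated by these components, and the relations are the divisors of the $z_D$.

(4) For $u\in Y_c(K)$, the character module of $\bI_u$ is $\Pic Y_{c,\bar K}$. This gives the first claim. If $S_D$ has degree $2$, its pull-back to $\cU$ is geometrically irreducible and $\bT$-equivariant. It descends to a geometrically irreducible double cover of $U_{K_D}$. The points of $U(K)$ which lift to $K_D$-points of this cover form a thin set \cite[Proposition 3.2.1]{Se}.
\end{proof}

\subsection{}
The next lemma will show that the Brauer groups of the fibres do not affect the main term. We write $(\cdot,\cdot)_n$ for the cyclic symbol of order $n$.

\begin{Lem}\label{brauer}
There are an even integer $n$ and a finite Galois extension $E/K$, containing the $2n$-th roots of unity and the fields $K_D$, with the following properties. For $c\in S^\circ(K)$, the order of $\Br Y_c/\Br K$ divides $n$. If no $d_D(c)$ is a square in $E$ and $\xi\in\Br Y_c$ is not constant, then over $E$, up to a constant class,
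\begin{equation}\label{symb}
\xi=\sum_{D<D'}a_{DD'}(z_D,z_{D'})_n+\sum_D(z_D,c^{m_D})_n,\qquad m_D\in\z^{\mathcal A},
\end{equation}
and $m_D\not\equiv0\bmod n$ for some $D$.
\end{Lem}

\begin{proof}
We first check that $\Br\cT_{\bar K}=0$. A maximal torus of $\bG_0$ has finitely many fixed points on $X_{\bar K}$, so $X_{\bar K}$ contains an open affine space. The divisors in its complement form a basis of the Picard group; let $w_i$ be their equations. Every Brauer class on $\cT_{\bar K}$ is then a combination of symbols $(w_i,w_j)_k$. Its residue along $w_i=0$ is a monomial in the other $w_j$. Restricting this monomial to a $\bT$-orbit in that divisor shows that the residue vanishes only if $k$ divides all exponents. So the class is zero.

The group $\Br Y_{c,\bar K}\simeq\Pic\bI_{u,\bar K}$ is finite \cite[Proposition 2.10]{CX}. The group $H^1(K,\Pic Y_{c,\bar K})$ has bounded order by Lemma \ref{stab}. This gives $n$.

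Let $E_0\supset\mu_{2n}$ be a number field over which $\bB$, the functions $t_\alpha,z_D$ and the product decomposition of the open $\bB$-orbit are defined. By the structure of the Brauer group of a split torus, $\xi$ has the form \eqref{symb} over $E_0$, with some $e_D\in E_0^\times$ in place of $c^{m_D}$. Extend $(a_{DD'})$ to an alternating matrix and put $\phi_D=\prod_{D'}z_{D'}^{a_{DD'}}$. Since $\xi$ is unramified, $e_D\phi_D$ is an $n$-th power on each component of $\{z_D=0\}\cap Y_{c,E_0}$.

The open $\bB$-orbit of $\{z_D=0\}$ is a homogeneous fibration over $S_D$ with connected fibres. The $\mu_n$-torsor defined by $\phi_D$ is trivial on one geometric fibre, so it comes from $S_D$. Now $S_D$ is a split torus over $E_0$. Hence on $\{z_D=0\}$, modulo $n$-th powers,
$$\phi_D\equiv\gamma_Dt^{-m_D}(\sqrt{d_D})^{j},\qquad j\in\{0,1\},$$
with $j=0$ if $S_D=S^\circ$. The constants $\gamma_D$ lie in a finite set independent of $c$, because there are finitely many $\phi_D$ modulo $n$-th powers.

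If $S_D=S^\circ$, we get $e_D\equiv\gamma_D^{-1}c^{m_D}$. Otherwise put $d=d_D(c)$. Then $e_D\gamma_Dc^{-m_D}(\sqrt d)^j$ is an $n$-th power in the quadratic field $E_0(\sqrt d)$. If $j=1$, taking norms shows that $d$ is a square in $E_0$, which is excluded. So $j=0$. By Kummer theory, $e_D\gamma_Dc^{-m_D}$ equals $1$ or $d^{n/2}$ modulo $E_0^{\times n}$. Since $d_D^{n/2}$ is an $n$-th power on $S_D$, we may absorb it in $\gamma_Dt^{-m_D}$. So again $e_D\equiv\gamma_D^{-1}c^{m_D}$. Let $E\supset E_0$ be Galois over $K$ and contain the $n$-th roots of all possible $\gamma_D$. This proves \eqref{symb}.

Suppose that all $m_D\equiv0$. Then $\sum a_{DD'}(z_D,z_{D'})_n$ is unramified on $\cT_{\bar K}$, hence zero, so all $a_{DD'}\equiv0$. Thus $\xi$ is constant over $E$. Its class in $H^1(K,\Pic Y_{c,\bar K})$ is therefore inflated from the invariants of $\op{Gal}(\bar K/E)$ in $\Pic Y_{c,\bar K}$. These invariants vanish by Lemma \ref{stab}(3). So $\xi$ is constant.
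\end{proof}

The lemma remains true for any larger Galois $E$. We take $E$ so large that $\bG$ splits over $E$ and there is a point $u_0\in\cU(E)$ with $\bH_{u_0}^0$ split.

\subsection{}
Let $\bN$ be the product of the $K$-simple factors of $\bL$ to which $\bH_u^{+}:=(\bH_u^0)^+$ projects nontrivially. It does not depend on $u$.

\begin{Lem}\label{types}
Every other $K$-simple factor $\bL_i$ is geometrically a product of copies of $\SL_2$, and is of one of the following types.
\begin{itemize}
\item[(T)] In each geometric factor, $\bH_u$ centralizes a maximal torus. The image of this torus in $\bG^{\ad}$ lies in $\bH_u/\bZ$.
\item[(N)] The image of $\bL_i$ in $\bG_1$ is a direct factor $\bL_i^{\ad}$. The group $\bI_u\cap\bL_i$ is a maximal torus of $\bL_i$, and $\bI_u$ projects onto it.
\end{itemize}
\end{Lem}

\begin{proof}
The image of $\bH_u^0$ in a geometric factor of $\bL_i^{\ad}$ is a spherical torus. By a dimension count, the factor has type $A_1$ and the torus is maximal. Let $\mathbf A\subset\SL_2$ be its preimage. Each element of $\bH_u$ centralizes or inverts $\mathbf A$. Whether inversion occurs is the same for all geometric factors of $\bL_i$, since they are Galois conjugate.

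If there is no inversion, $\mathbf A$ acts on $U$ by equivariant automorphisms. By \S\ref{group}, each of its elements moves $\pi(u)$ in the same way as a central element of $\bG_0$. This is (T).

Suppose that $w\in\bH_u$ inverts $\mathbf A$. Both $w$ and $\mathbf A$ normalize $\bH_u^0$, and $N(\bH_u^0)/\bH_u^0$ is commutative. So $\mathbf A=[w,\mathbf A]\subset\bI_u$. In particular the centre of $\bL_i$ acts trivially on $\cT$. Since $\bI_u\subset\bH_u^0$, this is (N).
\end{proof}

\subsection{}
Restriction of scalars preserves spherical varieties, universal torsors, the cone $\Lambda$, the measure $\tau$ and the set $\cT(K)^\flat$. So it suffices to prove Theorem \ref{tors} over $\q$. \emph{In Sections \ref{s3}--\ref{s5} we take $K=\q$.} Integral models are fixed away from finitely many primes.

\section{Adelic periods}\label{s3}

\subsection{Nondivergence for tori}
An adelic norm on a $\q$-vector space $W$ is given by a lattice in $W$ and a Euclidean norm on $W_\br$. It induces norms on the exterior powers. For a nonzero vector $w$ over a number field $F$, put
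$$h(w)=\sum_v\frac{[F_v:\q_v]}{[F:\q]}\log\|w\|_v .$$
We define $h(gw)$ in the same way for $g\in\op{GL}(W)(\A)$. For a $\q$-subspace $\Delta$, let $h(\Delta)$ be the height of a generator of $\det\Delta$, and give the zero subspace height $0$. We use two classical facts. First,
\begin{equation}\label{submod}
h(\Delta\cap\Delta')+h(\Delta+\Delta')\le h(\Delta)+h(\Delta').
\end{equation}
Second, if $h\ge-A$ on $W-\{0\}$, then $h\ge-dA-O(1)$ on the nonzero vectors of $\bigwedge^dW_{\bar\q}$. This follows from the product formula, applied to the coordinates in a reduced basis.

Let a connected $\q$-group $\bJ$ act on $W$, with $\bJ^+$ acting trivially. Then $W_{\bar\q}$ is a sum of weight spaces; let $e_\chi$ be the projectors onto them. The \emph{type} of $(\bJ,W)$ consists of the character lattice of $\bJ_{\bar\q}$, the list of weights, and the finite group through which Galois acts.

\begin{Thm}\label{nd}
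Fix a type and $\e>0$. There is an integer $M$ such that the following holds for any $Q$ and all $A\ge A_0(\e,Q)$. Suppose that
\begin{itemize}
\item[(a)] $h(\Delta)\ge0$ for every $\bJ$-stable $\q$-subspace $\Delta\subset W$;
\item[(b)] for each $\chi$, the sum of the $\log^+\|e_\chi\|_v$, normalized as above, is at most $A$, and the archimedean norms of $e_\chi$ are at most $Q$;
\item[(c)] there is a set $\mathcal Q$ of $M$ primes $q\le Q$ at which $\bJ$ is split and all $e_\chi$ are integral.
\end{itemize}
Then outside a set of $j\in[\bJ]$ of measure at most $\e$, we have $h(jw)\ge-\e A$ for all nonzero $w\in W$.
\end{Thm}

\begin{proof}
Let $n=\dim W$. The constants $C$ below depend only on the type. Since $j\in\bJ(\A)^1$ has norm one and commutes with the $e_\chi$, the hypotheses also hold for the norm $w\mapsto\|jw\|$.

\emph{Step 1: a crude bound.} The nonzero weight components of a vector $w\in W-\{0\}$ form a basis of a stable $\q$-subspace, and each has height at most $h(jw)+A$. By Hadamard's inequality and (a), $h(jw)\ge-A$. Hence
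\begin{equation}\label{crude}
h(jw)\ge-CA\quad\text{for all nonzero }w\in\textstyle\bigwedge^dW_{\bar\q}.
\end{equation}

\emph{Step 2: leading subspaces.} Put $\delta=\e A/(2n+3)$. For $\Delta$ of dimension $d\ge0$, set
$$\Psi(j,\Delta)=-h(j\Delta)-\delta d(2n-d),\qquad\Psi(j)=\max_\Delta\Psi(j,\Delta).$$
Then $\Psi$ is a bounded function on $[\bJ]$. It suffices to show that the set where $\Psi>3\delta$ has measure at most $\e$.

Call $\Delta$ \emph{leading} if $\Psi(j,\Delta)>\Psi(j)-\delta$. If neither of $\Delta,\Delta'$ contains the other, \eqref{submod} gives
$$\Psi(j,\Delta\cap\Delta')+\Psi(j,\Delta+\Delta')\ge\Psi(j,\Delta)+\Psi(j,\Delta')+2\delta.$$
So the leading subspaces form a chain, and there are at most $n+1$ of them.

Suppose $\Psi(j)>\delta$, and let $w$ generate $\det\Delta$ for a leading $\Delta$. Then $h(jw)<0$. By (a), $\Delta$ is not stable, so $w$ has at least two nonzero weight components $w_\chi$. Let $r=\eta\delta$, where $\eta>0$ is small in terms of the type. Call $q\in\mathcal Q$ \emph{bad} for $j$ if
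$$\|jw_\chi\|_q<e^{-r/3}\|jw\|_q$$
for some such $w$ and some nonzero $w_\chi$. Here an embedding $\bar\q\to\bar\q_q$ is fixed for each $q$. If $k$ primes are bad because of $w_\chi$, then (b) gives
$$h(jw_\chi)\le h(jw)+CA-kr/C.$$
By \eqref{crude}, at most $CA/r$ primes are bad for $j$. If $\Psi(j)\le\delta$, we call no prime bad.

\emph{Step 3: expansion.} Choose a geometric cocharacter $\lambda$ of $\bJ/\bJ^+$ which separates the distinct weights of each $\bigwedge^dW$. For $q\in\mathcal Q$ it lifts to $\bJ$ over $\q_q$. Given $q\ne q'$ in $\mathcal Q$, choose integers $k,k'$ such that $k\log q$ and $k'\log q'$ are $r+O_Q(1)$. Let $s\in\bJ(\A)$ have component $\lambda(q)^{-k}$ at $q$, component $\lambda(q')^{k'}$ at $q'$, and trivial components at the other primes. Each $\q$-character has norm $e^{O_Q(1)}$ on these. So we can choose the real component of $s$ such that $s\in\bJ(\A)^1$ and, by (b), such that it distorts the norm of $W_\br$ by a factor $e^{O_Q(1)}$.

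For $\eta$ small and $A$ large, $|h(sj\Delta)-h(j\Delta)|\le\delta/2$ for all $\Delta$. Suppose that $\Psi(j)>\delta$ and that $q,q'$ are not bad. For a leading $\Delta$, let $m_+>m_-$ be the extreme values of $\langle\chi,\lambda\rangle$ over the nonzero $w_\chi$. By (c),
$$h(sjw)-h(jw)\ge\Big(rm_+-\frac r3\Big)+\Big(-rm_--\frac r3\Big)-O_Q(1)\ge\frac r4.$$
The other subspaces satisfy $\Psi(sj,\Delta)\le\Psi(j)-\delta/2$. Hence $\Psi(sj)\le\Psi(j)-r/4$.

\emph{Step 4: invariance.} Put $\Psi_1=\max(\Psi-2\delta,0)$. The difference $\Psi_1(sj)-\Psi_1(j)$ has integral zero over $[\bJ]$ and is always at most $\delta/2$. If $q,q'$ are not bad, it is at most $0$, and it is at most $-r/4$ when $\Psi(j)>3\delta$. Averaging over the pairs $(q,q')$, we find
$$\frac r4\op{vol}\{\Psi>3\delta\}\le\delta\cdot\frac{CA}{rM}.$$
The ratios $\delta/r$ and $A/r$ depend only on $\e$ and the type. So the volume is at most $\e$ for $M$ large.
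\end{proof}

\subsection{Groups generated by unipotent elements}
Let $\bN$ be a simply connected semisimple $\q$-group with Lie algebra $\mathfrak n$. Let $\Sigma\supset\{\infty,p\}$ be a finite set of places, $\bN_\Sigma=\prod_{v\in\Sigma}\bN(\q_v)$, and $\Gamma\subset\bN_\Sigma$ a congruence lattice. Let $\nu_i$ be probability measures on $\bN_\Sigma/\Gamma$, invariant and ergodic under one-parameter unipotent subgroups $u_i$ of $\bN(\q_p)$. We use two known results.

\begin{itemize}
\item[(U1)] (Dani--Margulis; Kleinbock--Tomanov \cite[\S9]{KT}.) Let $g_i\Gamma$ be generic for $\nu_i$. Suppose that $h(g_i\Delta)$ is bounded below, uniformly in $i$, over the $\q$-subspaces $\Delta\subset\mathfrak n$ stable under $g_i^{-1}u_ig_i$. Then the sequence $\nu_i$ is tight.
\item[(U2)] (Ratner, Margulis--Tomanov, Mozes--Shah; see \cite{To} and \cite[Theorem 4.6]{GO}.) Suppose that $\nu_i$ tends to a probability measure $\nu$. Then $\nu$ is the invariant measure on a closed orbit $gM'\Gamma/\Gamma$, where $M'$ has finite index in $\bM_\Sigma$ for a connected $\q$-subgroup $\bM$ without characters. Moreover $\supp\nu_i\subset z_i\supp\nu$ for large $i$, with $z_i\to e$.
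\end{itemize}

\begin{Prop}\label{unip}
Let $V$ be the sum of the nontrivial irreducible constituents of $\bigwedge\mathfrak n$. Let $\bJ_i=\bJ_i^+$ be $\q$-subgroups of $\bN$, split at a fixed prime $p$ and contained in no proper normal $\q$-subgroup. Let $g_i\in\bN(\A)$, and suppose that
$$\inf\{h(g_iv):0\ne v\in V^{\bJ_i}\}\to\infty.$$
Then the probability measures on $g_i[\bJ_i]$ tend to the invariant measure on $[\bN]$.
\end{Prop}

\begin{proof}
Every $\q$-simple factor of $\bN$ is isotropic over $\q_p$. By strong approximation, it suffices to prove convergence on each $\bN_\Sigma/\Gamma$.

The nilpotent elements of $\mathfrak j_i=\op{Lie}\bJ_i$ form an irreducible variety which spans $\mathfrak j_i$ and has smooth $\q_p$-points. So there is a nilpotent $\zeta_i\in\mathfrak j_i\otimes\q_p$ lying in no proper $\q$-subspace of $\mathfrak j_i$. The same then holds for almost all of its $\bJ_i(\q_p)$-conjugates.

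The image of the measure on $g_i[\bJ_i]$ is invariant under $u_i=g_i\exp(\q_p\zeta_i)g_i^{-1}$. It suffices to treat an arbitrary sequence $\nu_i$ of its ergodic components, each taken outside a null set. The hypothesis is unchanged if $g_i$ is multiplied on the right by an element of $\bJ_i(\A)$. After doing so, and conjugating $\bJ_i$ by a rational element, we may assume that $g_i\in\bN_\Sigma$ and that $g_i\Gamma\in\supp\nu_i$ is generic for $\nu_i$.

A $\q$-subspace $\Delta$ stable under $\zeta_i$ is stable under $\bJ_i$, so $\bJ_i$ fixes $\det\Delta$. Either $\det\Delta$ has a nonzero component in $V$, and then $h(g_i\Delta)$ is large, or $\Delta$ is one of the finitely many ideals of $\mathfrak n$. By (U1), the $\nu_i$ are tight.

Let $\nu$ be a limit, and apply (U2). Since $\Gamma$ is countable, $u_ig_i\subset z_ig\bM_\Sigma\gamma_i$ for some $\gamma_i\in\Gamma$. Thus the Lie algebra $\mathfrak m_i$ of $\gamma_i^{-1}\bM\gamma_i$ contains $\zeta_i$ over $\q_p$, and so contains $\mathfrak j_i$. Hence $\bJ_i$ fixes $\det\mathfrak m_i$. On the other hand, $h(g_i\mathfrak m_i)=h(z_ig\mathfrak m)+O(1)$ is bounded. So for large $i$ the component of $\det\mathfrak m_i$ in $V$ vanishes, and $\bM$ is normal. Therefore $\bM=\bN$. Now $M'$ contains the unipotent elements of $\bN(\q_p)$, so its closed orbit is all of $\bN_\Sigma/\Gamma$ by strong approximation.
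\end{proof}

\subsection{Groups of type $A_1$}
Let $\bL_1=\op{Res}_{F/\q}\SL_1(D)$, where $D$ is a quaternion algebra, possibly split, over a number field $F$. We use Duke's theorem in the following form.

\begin{Thm}[{\cite[Theorem 4.6]{ELMV}}]\label{duke}
Let $\bJ_i\subset\bL_1^{\ad}$ be the maximal tori attached to quadratic subfields of $D$ whose discriminants tend to infinity, and let $g_i\in\bL_1^{\ad}(\A)$. Then every limit of the measures on $g_i[\bJ_i]$ is an $\bL_1(\A)$-invariant probability measure on $[\bL_1^{\ad}]$.
\end{Thm}

We also need a pointwise consequence of adelic mixing. Let $\mathcal F$ be a family of smooth functions of mean zero on $[\bL_1]$. Assume that they are invariant under a fixed compact open subgroup of $\bL_1(\A_f)$ and have uniformly bounded derivatives of each order, including order zero. Let $p$ be a large prime and $\SL_2(\q_p)$ a direct factor of $\bL_1(\q_p)$. The automorphic bound of \cite[\S3.5]{GMO} gives $\theta_0>0$ such that
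\begin{equation}\label{mix}
|\langle k\varphi,\varphi\rangle|\ll p^{-\theta_0}\qquad(\varphi\in\mathcal F,\ k\in\SL_2(\q_p)-\SL_2(\z_p)).
\end{equation}

\begin{Lem}\label{hecke}
There are $C,\theta>0$ with the following property. Let $g_0\in\PGL_2(\q_p)-\PGL_2(\z_p)$ and $K'=g_0^{-1}\SL_2(\z_p)g_0$. Let $l\in\bL_1(\A)$ and $A\ge0$ satisfy $h(g_0lw)\ge-A$ for all nonzero $w\in\op{Lie}\bL_1$. Then for $\varphi\in\mathcal F$,
$$\int_{K'}\varphi(kl)\,dk\ll p^{-\theta}e^{CA}.$$
\end{Lem}

\begin{proof}
Denote the integral by $\varphi'(l)$. The index of $K'\cap\SL_2(\z_p)$ in $K'$ is at least $p$. So by \eqref{mix},
$$\|\varphi'\|_2^2=\int_{K'}\langle k\varphi,\varphi\rangle\,dk\ll p^{-1}+p^{-\theta_0}.$$
The function $\varphi'$ is uniformly Lipschitz for $\bL_1(\br)$. It is invariant under a compact open subgroup $K''$ of fixed volume which preserves the finite parts of the norm $w\mapsto\|g_0w\|$.

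Let $\Omega$ be the product of $K''$ and the ball of radius $r<1$ in $\bL_1(\br)$. The multiplicity of the map $\Omega l\to[\bL_1]$ is at most a constant times the number of automorphisms of bounded norm of the lattice attached to $g_0l$. This lattice has fixed covolume and first minimum at least $e^{-A}$, so the number is $O(e^{CA})$. Therefore $|\varphi'(l)|\ll r+r^{-C}e^{CA}\|\varphi'\|_2$. Take $r$ to be a small negative power of $p$.
\end{proof}

\section{Volume asymptotics}\label{s4}

Call $f=\prod_vf_v\ge0$ \emph{standard} if $f_v\in C_c(\cT(\q_v))$, each $f_p$ is locally constant, and either $f_p=1_{\cT(\z_p)}$ for almost all $p$ or $f_p=1_{\cT^\circ(\z_p)}$ for almost all $p$. Write $f^g(u)=f(gu)$, and put
$$M_y(f)=\int_{[\bL]}N_y(f^l)\,dl.$$
Let $y_\alpha=\langle D_\alpha,y\rangle$ and $V_y=\prod_\alpha e^{y_\alpha}$. The points $x$ contributing to $M_y(f)$ have $t(x)$ in a set
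$$\mathcal B_y=\{c\in\mathfrak d_0:\ \Nm c\ne0,\ |c_\alpha|\le C_0e^{y_\alpha}\text{ for all }\alpha\}.$$
Here $\mathfrak d_0$ is a fractional ideal of the \'etale algebra $S(\q)$, and $\mathfrak d_0,C_0$ depend on $f$. We write $\mathbb E_y=V_y^{-1}\sum_{c\in\mathcal B_y}$, and call $\mathbb E_y1_{\mathcal E}$ the \emph{density} of a set $\mathcal E$.

\begin{Thm}\label{vol}
Let $f$ be standard.
\begin{enumerate}
\item For all $y\in\mathfrak a$, we have $M_y(f)\ll1$. The points $x$ with $t(x)$ in a set of density $\delta$ contribute $O(\delta^{1/2})$.
\item $M_y(f)\to\tau(f)$ as $y\to\infty$ regularly.
\end{enumerate}
\end{Thm}

\subsection{The mass formula}
Let $dt$ be a rational translation-invariant volume form on $S$. For $\xi\in\Br Y_c$, put
$$\sigma_v(c,\xi)=\int_{Y_c(\q_v)}f_v(u)\,e^{2\pi i\op{inv}_v\xi(u)}\,|\omega/dt|_v,\qquad\sigma_v(c)=\sigma_v(c,0).$$
Thus $\int\sigma_v\,|dt|_v=\int f_v\,|\omega|_v$. For admissible $c$, the Siegel--Weil formula reads
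\begin{equation}\label{sw}
\int_{[\bL]}\sum_{x\in Y_c(\q)}f(lx)\,dl=\sum_{\xi\in\Br Y_c/\Br\q}\ \prod_v\sigma_v(c,\xi),
\end{equation}
with the primes taken in increasing order.

We recall how this follows from known results; compare \cite[\S\S3--4]{BR}. By Lemma \ref{stab}, the stabilizers $\bI_x$ are connected and have no $\q$-characters. Unfolding, each $\bL(\q)$-orbit contributes the Tamagawa number of $\bI_x$ times the integral of $f$ over $\bL(\A)x$. This number is $\#\Pic\bI_x/\#\ker^1(\q,\bI_x)$ (\cite[\S10]{San}, \cite{Ko}), and $\bL(\A)x$ contains $\#\ker^1(\q,\bI_x)$ rational orbits. Further, $\Pic\bI_x\simeq\Br Y_c/\Br\q$, and an adelic orbit contains a rational point exactly when it is orthogonal to $\Br Y_c$ \cite[\S\S2--3]{CX}. If $Y_c(\q)$ is empty, so is $Y_c(\A)^{\Br}$ \cite{Bo}. The sum over $\xi$ detects this orthogonality. Finally, no convergence factors appear, because the Euler product of $L(1,\rho_c)$ converges to its value.

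Consequently, if
$$\mathfrak S_y(c)=\sigma_\infty(a_y^{-1}c)\prod_p\sigma_p(c),$$
then the term $\xi=0$ of the fibre $Y_c$ contributes $V_y^{-1}\mathfrak S_y(c)$ to $M_y(f)$. There are fewer than $n$ other terms, none larger in absolute value.

\subsection{Local densities}
We say that $p$ has \emph{type $\alpha$} for $c$ if there is an embedding $E\to\q_p$ under which $c_\alpha$ has valuation $1$ and the other $c_\beta$ are units.

\begin{Lem}\label{local}
Each $\sigma_v$ is continuous on $S^\circ(\q_v)$, and $\sigma_v(c)\ll_v(1+|\log|\Nm c|_v|)^C$. For large $p$ and $c\in\mathcal B_y$, with $k=v_p(\Nm c)$, the following hold uniformly in $p$.
\begin{enumerate}
\item $\sigma_p(c)\ll(1+k)^C$.
\item If $k=0$, then $\sigma_p(c)=L_p(1,\rho_c)(1+O(p^{-2}))$.
\item If $k=1$, then $\sigma_p(c)=1+O(p^{-1/2})$.
\item If $\xi$ is as in \eqref{symb}, $n\nmid m_{D,\alpha}$ for some $D$, and $p$ has type $\alpha$ for $c$, then $\sigma_p(c,\xi)\ll p^{-1/2}$.
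\end{enumerate}
\end{Lem}

\begin{proof}
Let $\Omega$ be a compact neighbourhood of $e$ in $\bG(\q_v)$, equal to $\bG(\z_p)$ for large $p$. The set $\Omega c$ has measure $\gg|\Nm c|_v$. This is uniform in $p$, as the image of $\bG(\z_p)$ in $S^\circ(\z_p)$ has bounded index. Translating by $\Omega$, we obtain for any measurable $Z\subset\cT(\q_v)$
\begin{equation}\label{hom}
\op{vol}(Z\cap Y_c(\q_v))\ll|\Nm c|_v^{-1}\op{vol}\{u\in\Omega Z:\ |\Nm t(u)|_v\asymp|\Nm c|_v\},
\end{equation}
with equality in place of $\asymp$ for large $p$.

By Lemma \ref{special}(2), on a log resolution the form $\omega/\Nm t$ has at most simple poles. So the part of a compact set where $|\Nm t|_v\le r$ has volume $O(r(1+|\log r|)^C)$. For large $p$ the resolution has good reduction, and the set where $v_p(\Nm t)=k$ has volume $O((1+k)^Cp^{-k})$ \cite{De}. This proves the bound for $\sigma_v$ and (1). Continuity follows by translating with $\bG(\q_v)$ and using dominated convergence.

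The points of $\cT(\z_p)$ reducing outside $\cT^\circ$ form a $\bG(\z_p)$-stable set of volume $O(p^{-2})$. By \eqref{hom}, they contribute $O(p^{k-2})$. For $k\le1$, the remaining contribution is $p^{-\dim Y_c}$ times the number of $\mathbb F_p$-points of the fibre of $\cT^\circ$, because $t$ is smooth along it. For $k=0$ this number is $\#\bL(\mathbb F_p)/\#\bI_u(\mathbb F_p)$ by Lang's theorem, which gives (2). For $k=1$, Lemma \ref{special}(1) holds modulo large $p$, and the Lang--Weil estimate gives (3).

In (4), the points where some $z_D$ is not a unit contribute $O(1/p)$. At the other points, $e^{2\pi i\op{inv}_p\xi}$ is a constant times $\chi(\prod_Dz_D^{m_{D,\alpha}})$, where $\chi$ is a character of $\mathbb F_p^\times$ of order $n$. By Lemma \ref{special}(1), this monomial is not geometrically an $n$-th power on the fibre. The Lang--Weil estimate for the associated cyclic covers gives (4).
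\end{proof}

\subsection{Averages over the base}
For every fractional ideal $\mathfrak d$ and all $r_\alpha>0$, the product formula and a packing argument give
\begin{equation}\label{box}
\#\{c\in\mathfrak d:\ \Nm c\ne0,\ |c_\alpha|\le r_\alpha\}\ll(\op N\mathfrak d)^{-1}\prod_\alpha r_\alpha.
\end{equation}
As $y\to\infty$ regularly, $\mathcal B_y$ equidistributes in residue classes to moduli up to $e^{\eta|y|}$, for some $\eta>0$. We note two consequences.
\begin{itemize}
\item[(S1)] The $c$ for which some $d_D(c)$ is a square in a given number field have density $o(1)$. Indeed, modulo each large prime split in that field and in $E$, about half the classes are excluded.
\item[(S2)] Let $\mathcal P$ be a set of large primes $p\le e^{\eta|y|/10}$ which split in $E$. The $c$ having no prime of type $\alpha$ in $\mathcal P$ have density $O((\sum_{p\in\mathcal P}1/p)^{-1})$. Indeed, having type $\alpha$ is a condition modulo $p^2$ of density $\asymp1/p$, and Chebyshev's inequality applies.
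\end{itemize}

The next lemma is proved by the usual method for the distribution of $L(1,\chi)$; compare \cite{GS}.

\begin{Lem}\label{Lval}
For every $k>0$, we have $\mathbb E_y\,1_{c\text{ admissible}}L(1,\rho_c)^k\ll_k1$ for all $y$. For $\e>0$, the admissible $c$ with $|\log\prod_{p>p_0}L_p(1,\rho_c)|>\e$ have density tending to $0$, as first $y\to\infty$ regularly and then $p_0\to\infty$.
\end{Lem}

\begin{proof}
By H\"older's inequality, it suffices to treat one character $\chi_{d(c)}$ over $F=K_D$, where $d=d_D$. Discard the field factors of $S(\q)$ on which the character occurring in $d$ is a square; at least one factor remains. Let $P$ be the largest $e^{y_\alpha}$ among the remaining factors, and let $c'$ be the corresponding component of $c$. Fix the other components. If $P$ is bounded, only finitely many characters occur, so assume that $P$ is large. The conductor of $\chi_{d(c)}$ has norm at most $P^C$.

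For large $p$ prime to the remaining components of $c$, put $b_p(c')=\sum_{\op N\mathfrak p=p}\chi_{d(c)}(\mathfrak p)$. Otherwise put $b_p(c')=0$. By Lang's theorem, each summand is a constant times a nontrivial quadratic character of $c'$ modulo $p$. So $b_p$ has mean zero. By the large sieve with the primes up to $P^{1/2}$, a given character equals $\chi_{d(c)}$ for a proportion $O(P^{-1/3})$ of the $c'$.

By the zero density estimate of \cite[\S4]{We}, only $O(P^{C'\delta})$ ray class characters of $F$ with conductor norm at most $P^C$ have a zero with $\Re s\ge1-\delta$ and $|\Im s|\le P$. For small $\delta$, they account for a proportion $O(P^{-1/4})$ of the $c'$. Since $L(1,\chi)\ll\log P$, these $c'$ can be ignored. For the others, the explicit formula shows that the primes above $P_1=(\log P)^{4/\delta}$ contribute $o(1)$ to $\log L(1,\chi)$. Hence
$$\log\prod_{p>p_0}L_p(1,\chi_{d(c)})=\sum_{p_0<p\le P_1}\frac{b_p(c')}p+O\Big(\frac1{p_0}+\sum_{p\mid\Nm c,\ p>p_0}\frac1p\Big)+o(1).$$
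By \eqref{box}, the sum over $p\mid\Nm c$ has mean $O(1/p_0)$ and bounded exponential moments.

The first sum is $O(\log\log P_1)$. Its moments of order $2m\le\log\log P$ differ by $O(P^{-1/2})$ from those of a sum of independent variables of mean zero and size $O(1/p)$. They are therefore at most $(Cm/p_0)^m+O(P^{-1/2})$. The case $m=1$ gives the second assertion, and expanding the exponential gives the first.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{vol}]
By Lemma \ref{local}, for each $k$,
$$\Big(\frac{\mathfrak S_y(c)}{L(1,\rho_c)}\Big)^k\ll\Big(1+\Big|\log\frac{V_y}{|\Nm c|}\Big|\Big)^C\sum_{\mathfrak d\mid c\mathfrak d_0^{-1}}g(\mathfrak d).$$
Here $g$ is multiplicative over the rational primes. It equals $Cp^{-1/2}$ on ideals of norm $p$, and $Cj^C$ on ideals of norm $p^j$ with $j\ge2$. Thus $\sum g(\mathfrak d)/\op N\mathfrak d<\infty$, and by \eqref{box} the divisor sum has bounded mean. Its powers are bounded by sums of the same kind. If $|\Nm c|\le\delta V_y$, then $|c_\alpha|\le\delta^{1/\#\mathcal A}e^{y_\alpha}$ for some $\alpha$. So by \eqref{box} the logarithm has bounded moments too. With Lemma \ref{Lval} we obtain
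$$\mathbb E_y\,1_{c\text{ admissible}}\,\mathfrak S_y(c)^2\ll1.$$
Now (1) follows from \eqref{sw} and the Cauchy--Schwarz inequality.

For (2), let $\mathfrak S_{y,p_0}(c)$ be the product $\mathfrak S_y(c)$ restricted to $\infty$ and the primes $p\le p_0$. The points $c$ equidistribute at these places, and the $\sigma_v$ are continuous on $S^\circ$ with bounded moments. So for large $p_0$,
$$\mathbb E_y\mathfrak S_{y,p_0}\to\int f_\infty|\omega|_\infty\prod_{p\le p_0}\int f_p|\omega|_p .$$
The right side tends to $\tau(f)$ as $p_0\to\infty$. In the same way $\mathbb E_y\mathfrak S_{y,p_0}^2$ tends to the product of the integrals of $\sigma_v^2$. This product is bounded in $p_0$, since $\prod_p\int\sigma_p$ converges absolutely and $\int_{S(\z_p)}(\sigma_p-1)^2\ll p^{-2}$ by Lemma \ref{local}.

Fix $\e>0$. For $p_0$ large and then $y$ large, all $c$ outside a set of density $\e$ have the following properties:
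\begin{itemize}
\item no $d_D(c)$ is a square in $E$, by (S1);
\item for every $\alpha$, some $p>p_0$ has type $\alpha$ for $c$, by (S2);
\item no $p>p_0$ has $p^2\mid\Nm c$, and $\sum_{p\mid\Nm c,\,p>p_0}p^{-1/2}\le\e$, by \eqref{box};
\item $\prod_{p>p_0}L_p(1,\rho_c)=1+O(\e)$, by Lemma \ref{Lval}.
\end{itemize}
For such $c$, Lemma \ref{local} gives $\mathfrak S_y(c)=(1+O(\e))\mathfrak S_{y,p_0}(c)$. By Lemmas \ref{brauer} and \ref{local}(4), each term with $\xi\ne0$ is smaller than the main term by a factor $O(p_0^{-1/2})$. The remaining $c$ contribute $O(\e^{1/2})$ to both $M_y(f)$ and $\mathbb E_y\mathfrak S_{y,p_0}$. This proves (2).
\end{proof}

\section{Equidistribution on the universal torsor}\label{s5}

Call a standard function $f$ \emph{special} if $f_p=1_{\cT^\circ(\z_p)}$ outside a finite set of places containing $\infty$, and $\supp f_v\subset\cU(\q_v)$ for $v$ in that set. We fix a special $f$, and let $y\to\infty$ regularly.

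\subsection{The measures $\mu_y$}
Consider the pairs $(g,x)\in\bG(\A)^1\times\cT(\q)^\flat$, modulo $(g\gamma,x)\sim(g,\gamma x)$ for $\gamma\in\bG(\q)$. Attach to such a pair the point $u=a_y^{-1}gx$, and define
$$d\mu_y=e^{-\kappa(y)}f(u)\,dg.$$
For a function $\varphi$ on $[\bG]$, we have $\int\varphi\,d\mu_y=\int_{[\bG]}\varphi(g)N_y(f^g)\,dg$.

Let $\bJ_x$ be a connected normal $\q$-subgroup of $\bH_x$, depending equivariantly on $x$. Unfolding through $\bJ_x(\A)^1\bH_x(\q)$ shows that $\mu_y$ is unchanged by averaging over the periods $\{(gj,x):j\in[\bJ_x]\}$. The point $u$ is constant on each period.

For a product $\bM$ of $\q$-simple factors of $\bL$, put $\Av_\bM\varphi(g)=\int_{[\bM]}\varphi(gm)\,dm$. This is the orthogonal projection onto the $\bM(\A)$-invariant functions. Since $\bG/\bL$ is a torus, $\bG(\A)^1=\Omega_0\bL(\A)\bG(\q)$ for a compact set $\Omega_0$. So we may always assume that $g\in\Omega_0\bL(\A)$. The functions $f^g$, $g\in\Omega_0$, are standard, have integral $\tau(f)$, and have a common standard majorant. By Theorem \ref{vol}, for bounded $\varphi$,
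\begin{equation}\label{avg}
\int\Av_\bL\varphi\,d\mu_y=\int_{[\bG]}\varphi(g)M_y(f^g)\,dg\longrightarrow\tau(f)\int_{[\bG]}\varphi .
\end{equation}
The same theorem has two further consequences. The distribution of $u$ under $\mu_y$ tends to $f\tau$. And a condition of small density on $t(x)$ has small $\mu_y$-measure.

\subsection{Heights of fixed vectors}
Let $V$ be a representation of $\bG^{\ad}$ over $\q$, with a fixed adelic norm.

\begin{Lem}\label{cov}
There is $c_0>0$ such that, for large $y$ and $(g,x)$ in the support of $\mu_y$, every eigenvector $v\in V$ of $\bH_x^0$ which is not fixed by $\bG$ satisfies $h(gv)\ge c_0|y|$.
\end{Lem}

\begin{proof}
The character of $\bH_x^0$ on $v$ is defined over $\q$. It is trivial on $\bI_x\subset\bH_x^0$, since $x\in\cT(\q)^\flat$. As $\bH_x/\bI_x$ is commutative, $\bH_x$ fixes this character.

Fix a decomposition of $V_{\bar\q}$ into irreducibles, and let $v'\ne0$ be a component of $v$ in a nontrivial summand $V'$. Then $h(gv)\ge h(gv')-O(1)$. The eigenspaces of $\bH_x^0$ in $V'$ are lines, so $v'$ is an eigenvector of $\bH_x$. Its character is trivial on $\bI_x$, so it extends to a character $\chi$ of $\bG_{\bar\q}$. Therefore $\gamma x\mapsto\chi(\gamma)^{-1}\gamma v'$ defines a morphism $\cU\to V'$.

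Multiply this morphism by a monomial in the $t_\alpha$ so that it has neither a zero nor a pole along any boundary divisor. We get $\Phi:\cT^\circ\to V'-\{0\}$, equivariant up to a character of $\bG$. Up to scalars there are finitely many such $\Phi$, one for each eigenline of a fixed stabilizer. The coordinates of $\Phi$ are sections of a class $\chi_\Phi\in\Pic X_{\bar\q}$. They are not all proportional, so $\chi_\Phi$ is effective and nonzero. Since $g\in\bG(\A)^1$ and $u$ lies in a compact subset of $\cT^\circ(\A)$,
$$h(gv')=h(\Phi(gx))=h(\Phi(a_yu))=\langle\chi_\Phi,y\rangle+O(1)\gg|y|.\qedhere$$
\end{proof}

\begin{Lem}\label{hyp}
Let $\bJ=\bH_x^0$ act on $W=V^{\bH_x^+}$, with the norm $w\mapsto\|gw\|$. Only finitely many types occur. There is $C$ such that, for any $M$ and $\e>0$, there is $Q$ with the following property. For large $y$, hypotheses {\rm(b)} and {\rm(c)} of Theorem \ref{nd} hold with $A=C|y|$, provided $u$ lies outside a set of $\mu_y$-measure at most $\e$.
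\end{Lem}

\begin{proof}
On the finite \'etale cover $\bG/\bH_{u_0}^0$ of $\cU_E$, the spaces $V^{\bH_u^+}$ form a vector bundle, and the weight projectors are regular endomorphisms of it. This gives the finiteness of types.

Since $\cU$ is the complement of $\Nm t=0$ in $\cT^\circ$, the poles of the projectors are bounded by a power of $\Nm t$. So for $u\in\supp f$, their norms at $v$ are $O(|\Nm t(u_v)|_v^{-C})$, with constant $1$ for almost all $v$. By the product formula, $\prod_v|\Nm t(u_v)|_v=V_y^{-1}$. Also $u_\infty$ lies in a compact subset of $\cU(\br)$. This proves (b).

Let $q$ be large and split in $E$. The orbit $\bG(\z_q)u_0$ has volume $\gg1$, and if $u_q$ lies in it then $q$ is as required in (c). Since $u$ has limiting distribution $f\tau$, these events are asymptotically independent. So for $Q$ large, at least $M$ of them occur with $q\le Q$, outside a set of measure at most $\e$.
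\end{proof}

\begin{Prop}\label{key}
Suppose that $V^{\bN}=0$. There is $c_1>0$ such that, outside a set of $\mu_y$-measure $o(1)$, we have $h(gv)\ge c_1|y|$ for all nonzero $v\in V^{\bH_x^+}$.
\end{Prop}

\begin{proof}
Let $\Delta\subset W=V^{\bH_x^+}$ be a nonzero $\bH_x^0$-stable $\q$-subspace. It is not $\bG$-stable, for otherwise $\bN$ would act trivially on it. By Lemma \ref{cov} applied to $\bigwedge V$, we have $h(g\Delta)\ge2c_1|y|\dim\Delta$ for some $c_1>0$.

Multiply the archimedean norm of $W$ by $e^{-2c_1|y|}$. Then hypothesis (a) of Theorem \ref{nd} holds, and Lemma \ref{hyp} supplies (b) and (c). Apply the theorem on each period of $\bH_x^0$, with arbitrarily small $\e<c_1/C$.
\end{proof}

\subsection{Weak convergence}
Let $\mathcal C$ be the space of bounded smooth functions on $[\bG]$ which are invariant under a compact open subgroup of $\bG(\A_f)$ and have bounded derivatives of each order. It is stable under the operators $\Av_\bM$.

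\begin{Prop}\label{wc}
For $\varphi\in\mathcal C$,
$$\int_{[\bG]}\varphi(g)N_y(f^g)\,dg\to\tau(f)\int_{[\bG]}\varphi .$$
\end{Prop}

\begin{proof}
As $\bZ$ acts trivially on $\cT$, we may assume that $\varphi$ is $\bZ(\A)^1$-invariant. The projection $\Av_\bL$ is the product of $\Av_\bN$ and the $\Av_{\bL_i}$, with $\bL_i$ as in Lemma \ref{types}. By \eqref{avg} and telescoping, it suffices to prove that $\int\varphi\,d\mu_y\to0$ whenever one of these factors annihilates $\varphi$.

We take $g\in\Omega_0\bL(\A)$. Fix the component of $g$ in $\Omega_0$ and its components in the other factors of $\bL$. Then $\varphi$ becomes a function of mean zero on $[\bN]$ or $[\bL_i]$. These functions have a common level and uniformly bounded derivatives.

\emph{Case 1: $\Av_\bN\varphi=0$.} Let $V$ be as in Proposition \ref{unip}. Outside a set of arbitrarily small measure, the conclusion of Proposition \ref{key} holds, and by Lemma \ref{hyp} the group $\bH_x^+$ is split at one of finitely many primes. Proposition \ref{unip} applies to a subsequence of any sequence of such pairs $(g,x)$ with $y\to\infty$. Hence the average of $\varphi$ over $g[\bH_x^+]$ tends to $0$ uniformly for these pairs.

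\emph{Case 2: $\Av_{\bL_i}\varphi=0$, with $\bL_i$ of type {\rm(N)}.} We view $\varphi$ as a function on $[\bG_1]$, of which $[\bL_i^{\ad}]$ is a direct factor. The torus $\bI_x\cap\bL_i$ is a quotient of $\bI_x$, so it is anisotropic. If it splits over a given number field containing $E$, then some $d_D(t(x))$ is a square in that field, by Lemma \ref{stab}. By (S1), the discriminant of its quadratic field exceeds any given bound outside a set of measure $o(1)$.

Let $\bJ_x=\bZ\cdot(\bI_x\cap\bL_i)$, a normal subgroup of $\bH_x$. Since $\bZ$ is quasi-trivial, $[\bJ_x]$ maps onto the adelic quotient of the corresponding maximal torus of $\bL_i^{\ad}$. By Theorem \ref{duke}, the average of $\varphi$ over $g[\bJ_x]$ tends to $0$ in measure.

\emph{Case 3: $\Av_{\bL_i}\varphi=0$, with $\bL_i$ of type {\rm(T)}.} Fix a geometric factor $\SL_2$ of $\bL_i$. The group $\bH_{u_0}$ fixes an element of $\mathfrak{sl}_2(E)$ with eigenvalues $\pm1$. This gives a nonconstant equivariant morphism $\vartheta:U_E\to\mathfrak{sl}_2$. Since $X$ is proper, $\vartheta$ has a pole of some order $k\ge1$ along some $D_\alpha$.

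Fix a small $\eta_2>0$, and then a much smaller $\eta_1>0$. By (S2), outside a set of arbitrarily small measure, $t(x)$ has a prime $p$ of type $\alpha$ with
$$e^{\eta_1|y|}\le p\le e^{\eta_2|y|}.$$
We choose $p$ and the embedding $E\to\q_p$ as functions of $u$. Since $u_p\in\cT^\circ(\z_p)$, we have $\|\vartheta(u_p)\|_p=p^k$. So in the tree of $\SL_2(\q_p)$, the base vertex $o$ is at distance $k$ from the apartment of $\vartheta(u_p)$. Let $o'$ be the nearest vertex of the apartment and $K'$ its stabilizer. Choose $g_0\in\PGL_2(\q_p)$ with $g_0o'=o$.

By Lemma \ref{types}, $\bH^0_{u_p}$ contains a split torus which maps, with kernel $\bZ$, onto the centralizer of $\vartheta(u_p)$ in $\PGL_2\subset\bG^{\ad}$. Let $K_1$ be the maximal compact subgroup of its group of $\q_p$-points. The orbit $K_1o$ consists of $(p-1)p^{k-1}$ of the $(p+1)p^{k-1}$ vertices of the sphere $K'o$. If $k_1\in K_1$ and $k'\in K'$ satisfy $k_1^{-1}o=k'^{-1}o$, then $k_1k'^{-1}\in\bG(\z_p)$. So the averages of $\varphi$ over $K_1$ and over $K'$ differ by $O(1/p)$. The period $g[\bH_x^0]$ is $K_1$-invariant, and therefore
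\begin{equation}\label{per}
\int_{[\bH_x^0]}\varphi(gj)\,dj=\int_{[\bH_x^0]}\int_{K'}\varphi(k'gj)\,dk'\,dj+O(1/p).
\end{equation}

Apply Theorem \ref{nd} to $\bH_x^0$ acting on $W=\op{Lie}\bL_i$, with the norm $w\mapsto\|g_0gw\|$, scaled so that $W$ has height $0$. The element $g_0$ changes heights by $O(\eta_2|y|)$. Since $W$ is irreducible under $\bG$ over $\q$, Lemma \ref{cov} gives (a) for $\eta_2$ small. Lemma \ref{hyp} gives (b), with a larger $C$, and also (c), since $p>Q$. So for any $\e>0$, outside a set of measure $O(\e)$, we have $h(g_0gjw)\ge-\e|y|$ for all $w\ne0$.

By Lemma \ref{hecke}, the inner integral in \eqref{per} is then $O(e^{(C\e-\theta\eta_1)|y|})$. This tends to $0$ once $\e$ is small in terms of $\eta_1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{tors}]
Let $f$ be special. There are special functions $f_\pm$, with $\tau(f_+-f_-)$ arbitrarily small, such that $f_-^g\le f\le f_+^g$ for all $g$ near $e$ in $\bG(\A)^1$. Apply Proposition \ref{wc} to $f_\pm$, with $\varphi\ge0$ of integral one and supported near $e$. This gives $N_y(f)\to\tau(f)$.

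Next let $\Omega$ be a compact neighbourhood of $e$ in $\bL(\A)$. If $0\le f_1\le f_2^l$ for all $l\in\Omega$, then
\begin{equation}\label{upper}
N_y(f_1)\ll_\Omega M_y(f_2).
\end{equation}
With Theorem \ref{vol}(1), this shows that $N_y(f)$ is bounded for every $f\in C_c(\cT(\A))$.

Now let $f=f_\infty f_{\rm fin}$ be standard, with $f_p=1_{\cT(\z_p)}$ for almost all $p$. Fix $\Omega=\Omega_\infty\Omega_{\rm fin}$, where $\Omega_{\rm fin}$ is a compact open subgroup preserving $f_{\rm fin}$. The complement of $\cU(\q_v)$ is null, and $\cT(\z_p)-\cT^\circ(\z_p)$ has volume $O(p^{-2})$. So there is a special $f'$, with $f'_v\le f_v$ for all $v$, such that:
\begin{itemize}
\item $f_{\rm fin}-f'_{\rm fin}$ is $\Omega_{\rm fin}$-invariant and has arbitrarily small integral;
\item $f_\infty-f'_\infty$ is supported arbitrarily close to the $\bL$-stable set $(\cT-\cU)(\br)$.
\end{itemize}
Write
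$$f-f'=(f_\infty-f'_\infty)f_{\rm fin}+f'_\infty(f_{\rm fin}-f'_{\rm fin}).$$
For each summand, \eqref{upper} holds with our fixed $\Omega$ and with a function $f_2$ of arbitrarily small integral which is a difference of standard functions. By Theorem \ref{vol}(2), $\limsup N_y(f-f')$ is arbitrarily small. Hence $N_y(f)\to\tau(f)$. The general case follows by linearity and uniform approximation.
\end{proof}

\section{Manin's and Peyre's conjectures}\label{s6}

We return to an arbitrary number field $K$. Choose a basis of $\Pic X\otimes\q$ consisting of $-K_X$ and other line bundles. Give $-K_X$ its fixed metric, and the others any adelic metrics. The pull-back of each such bundle $\mathcal L$ to $\cT$ has a nowhere vanishing section $s_{\mathcal L}$ over $K$. Define $\mathbf h:\cT(\A)\to\mathfrak a$ by
$$\langle\mathcal L,\mathbf h(u)\rangle=-\sum_v\log\|s_{\mathcal L}(u_v)\|_v .$$
Then $\mathbf h(a_yu)=\mathbf h(u)+y$. For $u\in\cT(K)$, the vector $\mathbf h(u)$ consists of the logarithmic heights of $x=\pi(u)$, and we denote it by $\mathbf h(x)$. In particular $\kappa(\mathbf h(x))=\log\He(x)$.

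\begin{Prop}\label{multi}
For $\psi\in C(X(\A))$ and $w\in C_c(\mathfrak a)$, put
$$n(y)=\sum_{x\in X(K)^\flat}\psi(x)\,w(\mathbf h(x)-y).$$
Then $e^{-\kappa(y)}n(y)$ is bounded on $\mathfrak a$, and as $y\to\infty$ regularly it tends to
$$\beta(X)\int_{X(\A)^{\Br}}\psi\,d\tau_{\He}\cdot\int_{\mathfrak a}w(y')e^{\kappa(y')}\,dy'.$$
\end{Prop}

\begin{proof}
Let $\cT$ be a universal torsor. The map $(\pi,\mathbf h):\cT(\A)/\bT(K)\to X(\A)\times\mathfrak a$ is proper. So there is $f\in C_c(\cT(\A))$ with
$$\sum_{\gamma\in\bT(K)}f(\gamma u)=\psi(\pi u)\,w(\mathbf h(u)).$$
The points of $\pi(\cT(K))$ contribute $e^{\kappa(y)}N_y(f)$ to $n(y)$.

Locally, $\omega$ is the product of a volume form on $X$ and an invariant form on $\bT$. The convergence factors for $X$ and for $\bT$ are inverse to each other. Integrating along the fibres, as in \cite{Sal}, gives
$$\tau(f)=\tau(\bT)\int_{\pi(\cT(\A))}\psi\,d\tau_{\He}\cdot\int_{\mathfrak a}w(y')e^{\kappa(y')}\,dy',$$
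where $\tau(\bT)$ is the Tamagawa number of $\bT$.

Since $X_{\bar K}$ is rational, $\Br X$ is algebraic. By descent theory \cite{CS}, only finitely many universal torsors have adelic points, and each point of $X(K)$ lifts to a rational point of exactly one of them. A point of $X(\A)$ lifts to exactly $\#\ker^1(K,\bT)$ of them if it lies in $X(\A)^{\Br}$, and to none otherwise. Finally, Ono's formula \cite[\S10]{San} gives $\tau(\bT)\cdot\#\ker^1(K,\bT)=\beta(X)$. It remains to sum Theorem \ref{tors} over the torsors.
\end{proof}

\begin{proof}[\bf Proof of Theorems \ref{mt} and \ref{e}]
Thinness was shown in Lemma \ref{stab}(4). For the asymptotic formula we may assume $\psi\ge0$. Take $w\ge0$ of integral one, supported where $|\kappa|\le\e$. Then
$$\int_{\kappa(y)\le\log T-\e}n(y)\,dy\ \le\sum_{x\in X(K)^\flat,\ \He(x)\le T}\psi(x)\ \le\int_{\kappa(y)\le\log T+\e}n(y)\,dy .$$

The base locus of an effective class is $\bG_0$-stable, so it does not meet $U$. The corresponding height is therefore bounded below on $U(K)$. As the effective cone is polyhedral, $n(y)$ vanishes outside a bounded neighbourhood of $\Lambda$.

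Since $\kappa>0$ on $\Lambda-\{0\}$, we have
$$\int_{y\in\Lambda,\ \kappa(y)\le\log T}e^{\kappa(y)}\,dy\sim\alpha(X)\,T(\log T)^{b-1},$$
and the same holds for any bounded neighbourhood of $\Lambda$. All but an arbitrarily small proportion of this integral comes from a closed cone inside the interior of $\Lambda$. On that cone we use the limit in Proposition \ref{multi}, and elsewhere the upper bound. Letting $\e\to0$ proves Theorem \ref{e}.

Taking $\psi=1$ gives Theorem \ref{mt}. The constant is positive, because $X(\A)^{\Br}$ is open and contains $X(K)$.
\end{proof}

\end{document}
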